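\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAp}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\SO}{\mathrm{SO}(2,\R)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\nt}[1]{\|#1\|_{\T}}

\begin{document}

\title[The regularity threshold for Schr\"odinger cocycles]{The regularity threshold for reducibility or nonuniform hyperbolicity of quasiperiodic Schr\"odinger cocycles}
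\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every irrational frequency $\alpha$, every $C^r$ potential with $r>1$, and almost every energy, the Schr\"odinger cocycle either has a positive Lyapunov exponent or is continuously conjugate to rotations. In the second case it is reducible as soon as $r$ exceeds the Diophantine exponent of $\alpha$. We show by examples that neither threshold can be lowered. In particular, the Schr\"odinger conjecture on the boundedness of generalized eigenfunctions holds for all one-frequency $C^r$ potentials if and only if $r>1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$. To $\alpha\in\R$ and a continuous map $A:\T\to\SL$ one associates the \emph{cocycle} $(\alpha,A):(x,w)\mapsto(x+\alpha,A(x)w)$ on $\T\times\R^2$. Its transfer matrices and its Lyapunov exponent are
\[
A_k(x)=A(x+(k-1)\alpha)\cdots A(x),\qquad
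L(\alpha,A)=\inf_{k\ge1}\frac1k\int_\T\ln\|A_k(x)\|\,dx .
\]
A map $B$ \emph{conjugates} $(\alpha,A)$ to the cocycle given by $B(x+\alpha)A(x)B(x)^{-1}$. We call $(\alpha,A)$ \emph{$C^s$-conjugate to rotations} if the latter takes values in $\SO$ for some $B\in C^s(\T,\SL)$. We call it \emph{$C^s$-reducible} if the latter is constant for some $B\in C^s(\R/2\Z,\SL)$. Noninteger exponents refer to H\"older classes, and $R_\theta$ is the rotation of angle $2\pi\theta$.

If $\alpha$ is irrational, with continued fraction approximants $p_n/q_n$, its \emph{Diophantine exponent} is
\[
\tau(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{\ln q_n}\in[1,\infty].
\]
It is finite exactly when $\alpha$ is Diophantine, and it equals $1$ for almost every $\alpha$.

The \emph{Schr\"odinger cocycle} with potential $v:\T\to\R$ and energy $E$ is given by
\[
S_{v,E}(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.
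\]
For very regular potentials, its behavior at a typical energy is known.

\begin{prop}[Avila--Krikorian \cite{AK1}]
Let $\alpha$ satisfy a recurrent Diophantine condition \textup{(}a condition of full measure\textup{)}, and let $v$ be analytic. For almost every $E$, the cocycle $(\alpha,S_{v,E})$ is nonuniformly hyperbolic or analytically reducible.
\end{prop}

A $C^\infty$ version is also indicated in \cite{AK1}, and all Diophantine frequencies were reached in \cite{FK,AJ}. For Liouville frequencies one has to replace reducibility by conjugacy to rotations. In that form, the dichotomy was proved for every irrational $\alpha$ by Avila, Fayad and Krikorian \cite{AFK} in the analytic case, and by Cheng, Ge, You and Zhou \cite{CGYZ} in ultradifferentiable classes. The closest result to ours is the following.

\begin{prop}[Argentieri--Fayad \cite{AF}]
Let $\alpha$ be irrational and let $v$ be $C^\infty$. For almost every $E$, either $L(\alpha,S_{v,E})>0$ or $(\alpha,S_{v,E})$ is $C^\infty$-conjugate to rotations.
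\end{prop}

The local theorem behind it also holds in finite regularity: it gives a $C^{r_0}$ conjugacy for a $C^{50r_0}$ cocycle when $r_0\ge200$. (For local results in finite regularity with Diophantine frequency, see \cite{Ch,CG}.) Our purpose is to find out how many derivatives are really needed.

\begin{thmA}
Let $\alpha$ be irrational and let $v\in C^r(\T,\R)$, $1<r\le\infty$. For almost every $E$ such that $L(\alpha,S_{v,E})=0$:
\begin{enumerate}
\item $(\alpha,S_{v,E})$ is conjugate to rotations by a map which is $C^s$ for all $s<r-1$;
\item if $r>\tau(\alpha)$, then $(\alpha,S_{v,E})$ is conjugate to a constant rotation by a map which is $C^s$ for all $s<r-\tau(\alpha)$.
\end{enumerate}
\end{thmA}

\begin{thmAp}
Let $\alpha$ be irrational and let $A\in C^r(\T,\SL)$, $1<r\le\infty$, be homotopic to a constant. Then \textup{(1)} and \textup{(2)} hold for $(\alpha,R_\theta A)$, for almost every $\theta$ such that $L(\alpha,R_\theta A)=0$.
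\end{thmAp}

\begin{rem}
If $r>\tau(\alpha)$, uniformly hyperbolic cocycles are reducible too: their invariant splitting is $C^r$, and Lemma \ref{cohom} applies to the resulting diagonal cocycle. So for almost every $\alpha$, every $v\in C^r$ with $r>1$, and almost every $E$, the cocycle is nonuniformly hyperbolic or reducible.
\end{rem}

Both thresholds in Theorem A are optimal.

\begin{thmB}
There exist an irrational $\alpha$, a potential $v\in C^1(\T,\R)$ and a set of energies of positive measure for which $L(\alpha,S_{v,E})=0$ but the transfer matrices are unbounded. For these energies the cocycle is not $C^0$-conjugate to rotations.
\end{thmB}

\begin{thmC}
For every Diophantine $\alpha$ there is a potential $v$, of class $C^1$ and of class $C^r$ for all $r<\tau(\alpha)$, with the following property. For a set of energies of positive measure, $(\alpha,S_{v,E})$ is $C^0$-conjugate to rotations but is not $C^0$-reducible.
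\end{thmC}

\begin{rem}
Some finer questions are left open. The frequency in Theorem B is Liouville, and we do not decide whether, for a fixed Diophantine $\alpha$, conjugacy to rotations survives at $r=1$. We do not treat the endpoint $r=\tau(\alpha)>1$, and we do not claim that the loss of derivatives in (1) is the least possible. Special potentials can be much rougher than $C^1$ and still have reducible cocycles, as Wang and You \cite{WY} have shown.
\end{rem}

\subsection{Application to Schr\"odinger operators}
Consider the operator
\[
(H_{v,\alpha,x}u)(n)=u(n+1)+u(n-1)+v(x+n\alpha)u(n)
\]
on $\ell^2(\Z)$. The set $\Sigma_0=\{E:L(\alpha,S_{v,E})=0\}$ is an essential support of its absolutely continuous spectrum, for every $x$ \cite{S,LS}. The \emph{Schr\"odinger conjecture} predicts that for almost every $E\in\Sigma_0$ all solutions of $H_{v,\alpha,x}u=Eu$ are bounded. Avila \cite{A} disproved it for general uniquely ergodic base dynamics. Marx and Jitomirskaya \cite{MJ} asked about quasiperiodic potentials that are less regular than analytic, and the $C^\infty$ case was settled in \cite{AF}.

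\begin{cor}
The Schr\"odinger conjecture holds for all irrational $\alpha$ and all $v\in C^r(\T,\R)$ if and only if $r>1$.
\end{cor}

\begin{proof}
Use Theorems A and B. If the $A_k(x)$, $k\ge0$, are bounded for one $x$, then they are uniformly bounded along its orbit, hence on $\T$. So in Theorem B there is an unbounded solution for every $x$.
\end{proof}

The local part of the proof also gives the following.

\begin{cor}\label{small}
For $r>1$ there is $\eps>0$ such that, if $\|v\|_{C^r}<\eps$, then $H_{v,\alpha,x}$ has some absolutely continuous spectrum for every irrational $\alpha$ and every $x$.
\end{cor}

\subsection{Outline of the proofs}
Theorem A is obtained in three steps.
\begin{enumerate}
\item As in \cite{AK1}, Kotani theory reduces it to a rigidity statement for cocycles that are $L^2$-conjugate to rotations (\S\ref{s2}).
\item Such a cocycle can be conjugated $o(1/q_n)$-close to a constant rotation, in the $C^r$ norm at scale $1/q_n$ (\S\ref{s3}). This is a form of the convergence of renormalization of \cite{AK1,AK2}, and it starts from the a priori bounds of \cite{AK1}. An averaging formula lets us stay on the original circle.
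\item This amount of closeness suffices to run a Nash--Moser scheme, for every $r>1$ (\S\ref{s4}). The linearized equation is solved by a linear version of the ``cheap trick'' of \cite{FK,AFK,AF}, under an arithmetic condition modelled on that of \cite{AF}. The scale grows by a tiny power at each step, however large the gaps between the $q_n$ are. This is what keeps the loss close to one derivative.
\end{enumerate}

Theorem C is proved in \S\ref{s5} and Theorem B in \S\ref{s6}. For Theorem B we follow the principle of \cite{A}: slow deformations of periodic potentials lose a little spectrum and create slightly more growth near the band edges. The difficulty is to do this with $C^1$-small perturbations on the circle. We open very small gaps and sweep them slowly across the energy axis, in the manner of a Landau--Zener crossing \cite{Z}. A perturbation of $C^1$ size $\eps$ then costs measure $\eps^2$ and produces mean growth $\eps^2\ln(1/\eps)$. A stopping rule makes the perturbations converge in $C^1$ when only $\sum\eps_i^2$ is finite.

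\section{Notation and parameter exclusion}\label{s2}

We write $e(t)=e^{2\pi it}$, $\nt{t}$ for the distance from $t$ to $\Z$, $|f|_0$ for the supremum norm, and $\phi^{(k)}(x)=\sum_{j=0}^{k-1}\phi(x+j\alpha)$. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Matrices}
Identify $\R^2$ with $\C$, so that $R_\theta w=e(\theta)w$. For $z\in\C$ put
\[
P_zw=\sqrt{1+|z|^2}\,w+z\bar w .
\]
These are the positive symmetric matrices of $\SL$. Every element of $\SL$ is uniquely of the form $R_\phi P_z$ with $\phi\in\T$. Moreover $P_z^{-1}=P_{-z}$ and $P_zR_\phi=R_\phi P_{e(-2\phi)z}$. For small $y,d,f$ we have
\begin{equation}\label{triple}
P_{y+d}P_fP_{-y}=R_{\phi_1}P_{f+d+f_1},\qquad \phi_1,f_1=O\bigl((|y|+|d|+|f|)(|d|+|f|)\bigr).
\end{equation}
Indeed, $\phi_1$ and $f_1$ are real analytic, have no linear terms, and vanish when $d=f=0$. For the same reason the estimate holds in any Banach algebra of functions.

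\subsection{Norms and Birkhoff sums}
For $N\ge1$ let $\|f\|_{r,N}$ be the $C^r$ norm of $x\mapsto f(x/N)$. It is comparable to $|f|_0+N^{-r}[f]_r$, where $[f]_r$ is the top order seminorm, and it is an algebra norm with constants independent of $N$. For $N\le N'$ we have
\[
\|f\|_{r,N'}\le\|f\|_{r,N}\le(N'/N)^r\|f\|_{r,N'} .
\]
Let $\Pi_N$ be the Fourier multiplier $\varpi(l/N)$, where $\varpi$ is smooth, even, supported in $(-1,1)$ and equal to $1$ near $0$. It is bounded in all these norms, and
\[
\|\Pi_Nf\|_{m,N}\le C_m|f|_0\quad(m\ge0),\qquad \|f-\Pi_Nf\|_{r,N}\le CN^{-r}[f]_r .
\]

Let $\beta_n=q_n\alpha-p_n$. Recall that $1/(2q_{n+1})<|\beta_n|<1/q_{n+1}$, that $q_{n+2}\ge2q_n$, and that $|q_n\beta_{n-1}-q_{n-1}\beta_n|=1$. Any $q_n$ consecutive points of an orbit are $1/(2q_n)$-separated, and they come within $1/q_n$ of every point of $\T$. The Denjoy--Koksma inequality \cite{H} states that $|\psi^{(q_n)}-q_n\int\psi|_0\le\operatorname{Var}\psi$.

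Separation gives $\sum_{0<|l|<q_n}\nt{l\alpha}^{-2}\le Cq_n^2$. By Cauchy--Schwarz we get R\"ussmann's estimate \cite{R}: if $g$ is a trigonometric polynomial of degree $<q_n$ with zero mean, then the zero mean solution of $u(\cdot+\alpha)-u=g$ satisfies
\begin{equation}\label{russ}
|u|_0\le Cq_n|g|_0 .
\end{equation}

\begin{lemma}\label{birk}
For $r>1$ there are $C>0$ and $\theta<1$, independent of $\alpha$, such that
\[
\Bigl|\psi^{(q_k)}-q_k\int\psi\Bigr|_0\le C\theta^{k-n}q_n\|\psi\|_{r,q_n},\qquad k\ge n .
\]
\end{lemma}

\begin{proof}
Assume that $q_n\|\psi\|_{r,q_n}=1$ and let $m=\lfloor(n+k)/2\rfloor$. The variation of $\psi-\Pi_{q_m}\psi$ is at most $C(q_n/q_m)^{r-1}$, and we apply the Denjoy--Koksma inequality to it. By \eqref{russ}, $\Pi_{q_m}\psi-\int\psi=u(\cdot+\alpha)-u$ with $|\pa u|_0\le Cq_m$. The Birkhoff sum of this part is $u(\cdot+\beta_k)-u=O(q_m/q_{k+1})$. Both bounds are exponentially small in $k-n$.
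\end{proof}

\begin{lemma}\label{cohom}
Let $\tau(\alpha)<\tau<r$, and let $g\in C^r$ have zero mean. Then $g=u(\cdot+\alpha)-u$, where $u\in C^s$ for all $s<r-\tau$, and $|u|_0\le CN^\tau\|g\|_{r,N}$ for all $N\ge1$.
\end{lemma}

\begin{proof}
The first denominator above a number $M\geq1$ is $O(M^\tau)$. Apply \eqref{russ} to $\Pi_Ng$ and to the dyadic pieces $(\Pi_{2^{j+1}N}-\Pi_{2^jN})g=O(2^{-jr}\|g\|_{r,N})$, and sum.
\end{proof}

\subsection{Fibered rotation number}
Let $A$ be homotopic to a constant, and lift it to a map $\tilde A$ from $\T$ to the universal cover of $\SL$. This group acts on the line $\R$ covering the circle of directions, and $\tilde R_\theta$ acts as the translation by $\theta$. The \emph{fibered rotation number} is $\rho=\lim(\tilde A_k(x)y-y)/k$; it is well defined modulo $1$ \cite{JM}. It is continuous in $A$ and invariant under conjugacies homotopic to a constant. Clearly $k\rho$ lies between the extreme values of $\tilde A_k(x)y-y$, and
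\begin{equation}\label{rot}
\Bigl|\rho(\alpha,R_\phi P_f)-\int\phi\Bigr|\le C|f|_0 .
\end{equation}
For Schr\"odinger cocycles, $\rho$ is nonincreasing in $E$ and nondecreasing in $v$.

\begin{lemma}\label{lip}
Let $\mathcal E$ be a set of energies at which $(\alpha,S_{v,E})$ is $C^0$-conjugate to rotations, with uniformly bounded conjugacies. If $\rho(\mathcal E)$ has positive measure, then $\mathcal E$ has positive outer measure.
\end{lemma}

\begin{proof}
We may replace the conjugacy at $E\in\mathcal E$ by its positive part. It takes $S_{v,E'}$ to $R_\phi+O(|E-E'|)$, so $\rho$ is Lipschitz on $\mathcal E$ by \eqref{rot}.
\end{proof}

We will use the arithmetic condition
\begin{equation}\label{arith}
\nt{2q_k\rho}\ge\nu(k-n+1)^{-2}\qquad\text{for all }k\ge n .
\end{equation}
For given $\nu$ and $n$, it fails on a subset of $\T$ of measure less than $4\nu$. Let $\mathcal R_\alpha$ be the set of $\rho$ for which, for some $\nu>0$, \eqref{arith} holds for infinitely many $n$. Then $\mathcal R_\alpha$ has full measure. If $\rho\in\mathcal R_\alpha$ then $2\rho\notin\alpha\Z+\Z$, since otherwise $\nt{2q_k\rho}$ would decay exponentially.

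\subsection{$L^2$-estimates}
A cocycle is \emph{$L^2$-conjugate to rotations} if it is conjugated into $\SO$ by a measurable $B$ with $\|B\|\in L^2$. The next statement is due to Kotani, Simon \cite{S} and Deift--Simon \cite{DS} for Schr\"odinger cocycles. For both families, see \cite[Theorems 2.1--2.4]{AK1} and \cite{AK2}.

\begin{thm}\label{kotani}
Consider the family $E\mapsto(\alpha,S_{v,E})$ with $v$ continuous, or the family $\theta\mapsto(\alpha,R_\theta A)$ with $A$ continuous and homotopic to a constant. For almost every parameter with zero Lyapunov exponent, the cocycle is $L^2$-conjugate to rotations, and the monotone function $\rho$ has a nonzero derivative.
\end{thm}

On the set where a monotone function has a finite nonzero derivative, preimages of null sets are null. Hence:

\begin{cor}\label{excl}
For almost every parameter with zero Lyapunov exponent, the cocycle is $L^2$-conjugate to rotations and $\rho\in\mathcal R_\alpha$.
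\end{cor}

\section{A priori bounds}\label{s3}

In this section $\alpha$ is irrational, $1<r<\infty$, and $A\in C^r$ is homotopic to a constant and $L^2$-conjugate to rotations by $B$. We write $q=q_n$, and $o(1)$ refers to $n\to\infty$.

\begin{lemma}\label{flat}
After a constant conjugacy, there is $x_*\in\T$ with the following property for every $D\geq1$. Let $W=\{|x-x_*|\le D/q\}$. Uniformly over $0\le k\le Dq$ with $\nt{k\alpha}\le D/q$, the norm $\|A_k\|_{r,q}$ on $W$ is bounded, and $\tilde R_{-k\rho}\tilde A_k$ tends to the identity uniformly on $W$.
\end{lemma}

\begin{proof}
Let $Z_j(x)=\Ad(A_j(x)^{-1})\,(A^{-1}\pa A)(x+j\alpha)$, and let $O$ be the conjugated cocycle of rotations. Apply Birkhoff's theorem to the map $(x,g)\mapsto(x+\alpha,O(x)g)$ of $\T\times\SO$ and to the integrable function $\Ad(g^{-1}B(x))(A^{-1}\pa A)(x)$. It shows that $Z_j(x)$ has a Ces\`aro limit for almost every $x$.

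Choose such a point $x_*$, with limit $Z$. We require also that $B$ be approximately continuous at $x_*$, and that the averages of $\|B(x_*+j\alpha)\|^2$ converge. After a constant conjugacy $B(x_*)=\id$, so that $\|A_j(x_*)\|=\|B(x_*+j\alpha)\|$.

\emph{Step 1.} For every $k\le Dq$ we have $A_k(x_*)^{-1}A_k(x)=\prod_{j=k-1}^0(\id+X_j(x))$, where
\[
X_j(x)=\Ad(A_j(x_*)^{-1})\bigl(A(x_*+j\alpha)^{-1}A(x+j\alpha)-\id\bigr).
\]
On $W$ we have $\|X_j\|_{r,q}=O(\|A_j(x_*)\|^2/q)$. The sum of these norms is bounded, and therefore so is the norm of the product.

Moreover $X_j(x)=(x-x_*)Z_j(x_*)+o(\|A_j(x_*)\|^2/q)$. So the product over a block of $\delta q$ consecutive indices is $\exp(\delta q(x-x_*)Z)+O(\delta^2)+o(1)$. Since $\delta>0$ is arbitrary,
\begin{equation}\label{expo}
A_k(x_*)^{-1}A_k(x)=\exp(k(x-x_*)Z)+o(1),\qquad 0\le k\le Dq,\quad x\in W .
\end{equation}

\emph{Step 2.} Suppose in addition that $\nt{k\alpha}\le D/q$. Outside a subset of $W$ of measure $o(1/q)$, both $B(x)$ and $B(x+k\alpha)$ are $\id+o(1)$. There $A_k(x)$ is $o(1)$-close to $\SO$, and by \eqref{expo} the same holds on all of $W$. This gives the bound on $\|A_k\|_{r,q}$. It also shows that $\tilde A_k(x_*)$ is $o(1)$-close to some $\tilde R_{\theta_k}$. Taking $k=q$, we see that $\exp(tZ)=R_{bt}$ for some $b\in\R$.

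By continuity in $x$, \eqref{expo} holds in the universal cover. Compare the angles on the two sides of
\[
\tilde A_{q_n}(x_*+\beta_{n-1})\tilde A_{q_{n-1}}(x_*)=\tilde A_{q_{n-1}}(x_*+\beta_n)\tilde A_{q_n}(x_*).
\]
We get $b(q_n\beta_{n-1}-q_{n-1}\beta_n)=o(1)$, so $b=0$. Thus, for every $D$,
\begin{equation}\label{const}
\tilde A_k(x_*)^{-1}\tilde A_k(x)\to\id\quad\text{uniformly for }0\le k\le Dq,\ x\in W .
\end{equation}

\emph{Step 3.} It remains to see that $\theta_k=k\rho+o(1)$ for $k$ as in Step 2. Write any $y\in\T$ as $x+j\alpha$ with $|x-x_*|\le1/q$ and $0\le j<q$. Then $\tilde A_k(y)=\tilde A_j(x+k\alpha)\tilde A_k(x)\tilde A_j(x)^{-1}$. This is conjugate to $\tilde A_j(x)^{-1}\tilde A_j(x+k\alpha)\tilde A_k(x)$, which by \eqref{const} has translation number $\theta_k+o(1)$.

Every displacement of a lifted circle homeomorphism is within $1$ of its translation number. Hence $|\theta_k-k\rho|\le1+o(1)$. For fixed $M$ the same applies to $Mk$, and $\theta_{Mk}=M\theta_k+o(1)$ by \eqref{const}. So $|\theta_k-k\rho|\le1/M+o(1)$ for every $M$.
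\end{proof}

\begin{prop}\label{global}
Let $r'<r$. There are $B_n\in C^r(\T,\SL)$, homotopic to a constant, such that
\[
\bigl\|R_{-\rho}B_n(\cdot+\alpha)AB_n^{-1}-\id\bigr\|_{r',q_n}=o(1/q_n).
\]
\end{prop}

\begin{proof}
Take smooth functions $\chi,w\ge0$ on $\R$. We ask that $\chi=1$ on $[-1,1]$ with support in $[-2,2]$, and that $w=1$ on $[2,3]$ with support in $[1,4]$. Regard $\chi_n(x)=\chi(q(x-x_*))$ as a function on $\T$, and put
\[
a_j(x)=w(j/q)\chi_n(x+j\alpha),\qquad M(x)=\sum_ja_j(x)R_{-j\rho}A_j(x).
\]
Shifting the index gives
\[
M(x+\alpha)A(x)=R_\rho\sum_ja_j^+(x)R_{-j\rho}A_j(x),\qquad a_j^+(x)=w\Bigl(\frac{j-1}q\Bigr)\chi_n(x+j\alpha).
\]
The sums $a=\sum a_j$ and $a^+=\sum a_j^+$ are at least $1$.

Fix an interval $J$ of length $1/q$, and choose $0\le i<q$ such that $J+i\alpha$ lies within $2/q$ of $x_*$. Only $O(1)$ indices $j$ contribute on $J$, and they satisfy $0\le j-i\le5q$ and $\nt{(j-i)\alpha}\le5/q$. For them, Lemma \ref{flat} and interpolation give
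\[
R_{-j\rho}A_j=(\id+F_j)R_{-i\rho}A_i,\qquad \|F_j\|_{r',q}=o(1)\text{ on }J .
\]
Put $F=\sum(a_j/a)F_j$ and $F^+=\sum(a_j^+/a^+)F_j$. On $J$ we have
\[
M=a\,(\id+F)R_{-i\rho}A_i,\qquad M(\cdot+\alpha)A=a^+R_\rho(\id+F^+)R_{-i\rho}A_i .
\]
In particular $\det M>0$, and we set $B_n=M/\sqrt{\det M}$. Then $R_{-\rho}B_n(\cdot+\alpha)AB_n^{-1}$ is the matrix $(\id+F^+)(\id+F)^{-1}$, normalized to have determinant one. The weights $a_j/a$ and $a_j^+/a^+$ differ by $O(1/q)$ in the norm $\|\cdot\|_{r',q}$. Hence $\|F^+-F\|_{r',q}=o(1/q)$, which is the required estimate.

Finally, lift $B_n$ on $J$ to the point of the universal cover that is close to $\tilde R_{-i\rho}\tilde A_i$. By Lemma \ref{flat} this does not depend on the choice of $J$ and $i$. So $B_n$ has a continuous lift on $\T$.
\end{proof}

\section{Local conjugacy and rigidity}\label{s4}

\begin{prop}\label{local}
Let $1<r<\infty$, $0\le s<r-1$ and $\nu>0$. There are $\eps_*,C>0$ with the following property. Let $\alpha$ be irrational and $n\ge0$. Let $A\in C^r$ have a fibered rotation number $\rho$ satisfying \eqref{arith}, and assume that
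\[
\|R_{-\rho}A-\id\|_{r,q_n}\le\eps/q_n,\qquad 0<\eps\le\eps_* .
\]
Then some $B\in C^s$ conjugates $(\alpha,A)$ to $(\alpha,R_\phi)$, where
\[
|B-\id|_0\le\eps^{1/2},\qquad\|\phi-\rho\|_{r,q_n}\le C\eps/q_n .
\]
\end{prop}

\begin{proof}
Choose $\gamma$ with $\max\{s,(r-1)/2\}<\gamma<r-1$. Then choose $\eta\in(0,1)$ with $r(1-\eta)>1+\gamma$, and finally $0<\sigma<\gamma/4$ such that
\begin{equation}\label{param}
\sigma(r+2)<2\gamma-(r-1),\qquad s(1+\sigma)+2\sigma<\gamma .
\end{equation}
The first inequality implies $\gamma-2\sigma>\sigma(1+\gamma)$.

Write $A=R_{\phi_0}P_{f_0}$, where $\phi_0-\rho$ and $f_0$ have norm at most $\eps_0/q_n$, with $\eps_0=C\eps$. Define
\[
Q_0=\eps_0^{-1/\gamma},\qquad Q_{j+1}=Q_j^{1+\sigma},\qquad N_j=q_nQ_j/Q_0,\qquad\eps_j=Q_j^{-\gamma}.
\]
We construct successive conjugates $R_{\phi_j}P_{f_j}$ of $A$, all with rotation number $\rho$, such that
\begin{equation}\label{ind}
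\|f_j\|_{r,N_j}\le\eps_j/N_j,\qquad\|\phi_j-\rho\|_{r,q_n}\le2\eps_0/q_n .
\end{equation}
All constants below are independent of $j$, $n$ and $\alpha$, and $Q_0$ is as large as we wish. To describe one step we drop the index $j$ from $\phi$, $f$, $Q$ and $N$. Put
\[
N'=N_{j+1}=Q^\sigma N,\qquad K=Q^{\sigma(1-\eta)}N,\qquad g=\Pi_Kf,\qquad\psi=\Pi_N\phi .
\]
From \eqref{ind} and $\gamma<r-1$ we get
\begin{equation}\label{smooth}
\|f-g\|_{r,K}\le CQ^{-\sigma r(1-\eta)}\frac{\eps_j}N,\qquad
\|\phi-\psi\|_{r,N}\le\frac{C\eps_0q_n^{r-1}}{N^r}\le\frac{C\eps_j}N .
\end{equation}
Also $|\pa^m\psi|_0\le C_mN^{m-1}$ for $m\ge1$.

\emph{The small divisor.} Let $k$ be the largest index with $q_k\le N'$, and write $q=q_k$ and $\beta=\beta_k$. Then $k\ge n$ and $K|\beta|\le Q^{-\sigma\eta}$. Let $\delta=\nu(k-n+1)^{-2}$. Since $q/q_n\le Q^{1+\sigma}$, we have $\delta^{-1}\le C(\ln Q)^2$. By Lemma \ref{birk} and \eqref{rot},
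\[
|\psi^{(q)}-q\rho|_0\le C\theta^{k-n}\eps_0+CQ^{\sigma-\gamma}\le\delta/4 .
\]
So $\lambda=e(-2\psi^{(q)})$ satisfies $|1-\lambda|\ge\delta$ everywhere, by \eqref{arith}. The Denjoy--Koksma inequality, applied to $\pa^m\psi$, gives $|\pa^m\psi^{(q)}|_0\le C_mN^m$ for $m\ge1$. Since $K\ge N/\delta$, it follows that
\[
\|\lambda\|_{m,K}\le C_m,\qquad\|(1-\lambda)^{-1}\|_{m,K}\le C_m/\delta .
\]

\emph{The linearized equation.} Consider the operators
\[
Uy=e(-2\psi)\,y(\cdot+\alpha),\qquad Vy=\frac\lambda{1-\lambda}\bigl(y(\cdot+\beta)-y\bigr).
\]
Then $1-U^q=(1-\lambda)(1-V)$, and $\|Vy\|_{m,K}\le C_m\delta^{-1}Q^{-\sigma\eta}\|y\|_{m+1,K}$. Fix an integer $M>r/\eta$ and set
\[
w_0=\frac g{1-\lambda},\qquad w=\sum_{i=0}^{M-1}V^iw_0,\qquad y=\sum_{i=0}^{q-1}U^iw .
\]
Then $y-Uy=(1-U^q)w=g-h$, where $h=(1-\lambda)V^Mw_0$. Since $\|g\|_{m,K}\le C_m\eps_j/N$ for all $m$, we obtain
\[
\|w\|_{r,K}\le C\delta^{-1}\eps_j/N,\qquad\|h\|_{r,K}\le Q^{-\sigma r}\eps_j/N .
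\]
For $i\le q$ and $m\ge1$ we have $|\pa^m\psi^{(i)}|_0\le C_mqN^{m-1}\le C_m(N')^m$. So the operators $U^i$, $i\leq q$, are uniformly bounded for the norm $\|\cdot\|_{r,N'}$, and
\begin{equation}\label{ybound}
\|y\|_{r,N'}\le Cq\delta^{-1}\eps_j/N\le Q^{2\sigma-\gamma}.
\end{equation}

\emph{The new cocycle.} Conjugating by $P_y$ gives $R_\phi P_{y+d}P_fP_{-y}$, where
\[
d=e(-2\phi)\,y(\cdot+\alpha)-y=-g+h+\bigl(e(-2\phi)-e(-2\psi)\bigr)y(\cdot+\alpha).
\]
By \eqref{triple}, \eqref{smooth} and \eqref{ybound}, it equals $R_{\phi_{j+1}}P_{f_{j+1}}$ with
\begin{align*}
\|f_{j+1}\|_{r,N'}&\le C\bigl(Q^{-\sigma r(1-\eta)}+Q^{2\sigma-\gamma}\bigr)\frac{\eps_j}N\le Q^{-\sigma(1+\gamma)}\frac{\eps_j}N=\frac{\eps_{j+1}}{N_{j+1}},\\
\|\phi_{j+1}-\phi\|_{r,q_n}&\le C\Bigl(\frac{N'}{q_n}\Bigr)^rQ^{2\sigma-\gamma}\frac{\eps_j}N\le CQ^{\,r-1-2\gamma+\sigma(r+2)}\,\frac{\eps_0}{q_n}.
\end{align*}
The last exponent is negative by \eqref{param}. So the increments of $\phi_j$ add up to at most $\eps_0/q_n$, and \eqref{ind} holds for $j+1$.

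Denote by $y_j$ the function $y$ of step $j$. By \eqref{ybound}, $\|y_j\|_{C^s}\le Cq_n^sQ_j^{s(1+\sigma)+2\sigma-\gamma}$, which is summable. Also $\sum|y_j|_0\le CQ_0^{2\sigma-\gamma}=o(\eps^{1/2})$ as $\eps\to0$. Hence $P_{y_j}\cdots P_{y_0}$ converges in $C^s$ to the required conjugacy.
\end{proof}

\begin{thm}[Rigidity]\label{rigid}
Let $\alpha$ be irrational and let $A\in C^r$, $1<r\le\infty$, be homotopic to a constant. If $(\alpha,A)$ is $L^2$-conjugate to rotations and $\rho\in\mathcal R_\alpha$, then it satisfies conclusions \textup{(1)} and \textup{(2)} of Theorem A. The positive part of a continuous conjugacy to rotations is unique. A continuous conjugacy to $R_\rho$ that is homotopic to a constant is unique up to a constant rotation.
\end{thm}

\begin{proof}
Let $s+1<r'<r$. Choose $\nu$ such that \eqref{arith} holds for infinitely many $n$. For a large such $n$, Propositions \ref{global} and \ref{local} give $B\in C^s$, homotopic to a constant, which conjugates $A$ to $R_\phi$. Here $\phi\in C^{r'}$ and $\int\phi=\rho$.

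Let $B'$ be another continuous conjugacy to rotations, and let $P_z$ be the positive part of $B'B^{-1}$. Then $z(x+\alpha)=e(2\phi(x))z(x)$, so $|z|$ is constant. If $z\ne0$ has degree $l$, integrating its argument gives $2\rho\equiv l\alpha$ modulo $1$, which is excluded. So $B$ and $B'$ have the same positive part. This positive part is itself a conjugacy to rotations, and it is $C^s$ for every $s<r-1$. This proves (1).

If $s+\tau(\alpha)<r'<r$, Lemma \ref{cohom} gives $u\in C^s$ such that $R_uB$ conjugates $A$ to $R_\rho$. Two conjugacies to $R_\rho$ that are homotopic to a constant differ by some $R_{u}$ with $u(\cdot+\alpha)=u$. Such a $u$ is constant, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorems A and A$'$]
Combine Corollary \ref{excl} with Theorem \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{small}]
For $E\in[-1,1]$, a bounded constant matrix conjugates $S_{v,E}$ to $R_\rho+O(\|v\|_{C^r})$. As $E$ varies, $\rho$ covers an interval of length at least $1/7$. Apply Proposition \ref{local} with $n=0$ and $\nu=1/100$. By Lemma \ref{lip}, $\Sigma_0$ has positive measure.
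\end{proof}

\section{Nonreducible cocycles}\label{s5}

\subsection{Perturbations of the potential}
Let $X=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$, so that $S_{v+\xi,E}=S_{v,E}(\id+\xi X)$. Given $B\in\SL$, let $b\in\C$ be its second column and put $\kappa=|b|^2$. Then $BXB^{-1}w=\frac i2(\kappa w-b^2\bar w)$, and therefore
\begin{equation}\label{kick}
\id+\xi BXB^{-1}=R_\phi P_z,\qquad\phi=\frac1{2\pi}\arctan\frac{\xi\kappa}2,\quad z=-\frac i2\,\xi b^2e(-\phi).
\end{equation}

In both constructions the potential is a series $\sum\xi_i$ in which $|\pa\xi_i|_0$ may be of order $\eps_i$, with $\sum\eps_i=\infty$. The following stopping rule, applied to $g_i=\pa\xi_i$, makes it converge in $C^1$.

\begin{lemma}\label{stop}
There is $c_0>0$ with the following property. Let $\eps_i>0$ and $\sum\eps_i^2\le c_0$. There is a rule assigning to continuous real functions $g_1,\dots,g_{i-1}$ on $\T$ a smooth function $\chi_i:\T\to[0,1]$, such that the following holds. If
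\begin{equation}\label{budget}
|g_j|\le7\eps_j\chi_j+\eps_j^2,\qquad\Bigl|\int g_jg_l\Bigr|\le\eps_j^2/j\quad(l<j)
\end{equation}
for all $j<i$, then $\int\chi_i\ge9/10$. If \eqref{budget} holds for all $j$, then $\sum g_j$ converges uniformly.
\end{lemma}

\begin{proof}
Choose $1=i_0<i_1<\cdots$ with $\sum_{j\ge i_k}\eps_j^2\le c_04^{-k}$. For $i_k\le i<i_{k+1}$ put $W_i=\sum_{i_k\le j<i}g_j$. Take $\chi_i=1$ where $|W_i|\le2^{-k}$, and $\chi_i=0$ where $|W_i|\ge2^{1-k}$.

By \eqref{budget}, $\int W_i^2\le Cc_04^{-k}$. Chebyshev's inequality gives $\int\chi_i\ge9/10$ if $c_0$ is small. At a point where $|W_i|\ge2^{1-k}$, the next increment is at most $\eps_i^2$. Elsewhere it is at most $C2^{-k}$. So all partial sums of the $k$-th block are bounded by $C2^{-k}$.
\end{proof}

Note that \eqref{budget} holds for large $q$ if $g_j=\eps_j\chi_j(x)\varsigma(q(x-x_0))+o(1)$, where $\varsigma$ is periodic with zero mean and $|\varsigma|\le7$.

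\subsection{The inductive step}
Fix a Diophantine $\alpha$, and an infinite set $\mathcal N$ of indices along which $\ln q_{n+1}/\ln q_n\to\tau(\alpha)$. Thus $|\beta_n|=q_n^{-\tau(\alpha)+o(1)}$ for $n\in\mathcal N$.

We call $(v,\Gamma)$ \emph{admissible} if $v$ is $C^\infty$, $\Gamma\subset[1/8,3/8]$ is compact, and the following hold.
\begin{itemize}
\item The quantity $(1+|k|)^2\nt{2\rho-k\alpha}$ is bounded away from $0$ for $\rho\in\Gamma$ and $k\in\Z$.
\item For each $\rho\in\Gamma$ there is an energy $E$ at which $S_{v,E}$ is conjugated to $R_\rho$ by $B=R_uP_z$, with $u:\T\to\R$. These $B$ are uniformly bounded in every $C^k$, and $\sup_\rho|z|_0<1$.
\end{itemize}
By gap labelling \cite{JM}, $E$ is determined by $\rho$. For $v=0$ we have $E=2\cos2\pi\rho$, and $B$ is constant with $|z|\le1/2$. So there is an admissible pair $(0,\Gamma)$ with $|\Gamma|>0$.

\begin{lemma}\label{stepC}
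Let $(v,\Gamma)$ be admissible, let $\chi:\T\to[0,1]$ be smooth with $\int\chi\ge9/10$, and let $\eps,\delta\in(0,1)$. For large $n\in\mathcal N$, put $\xi=\eps\beta_n\chi(x)\cos2\pi q_nx$. Then there is an admissible pair $(v+\xi,\Gamma')$ with $\Gamma'\subset\Gamma$ and $|\Gamma\setminus\Gamma'|<\delta$, whose data satisfy
\[
|E'-E|<\delta,\qquad|z'-z|_0<\delta,\qquad\osc u'\ge\osc u+c\eps .
\]
Here $c>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Write $q=q_n$ and $\beta=\beta_n$, and let $\rho\in\Gamma$. By monotonicity there is $E'$ with $|E'-E|\le|\beta|$ and $\rho(\alpha,S_{v+\xi,E'})=\rho$. Fix $\tau=\tau(\alpha)+1/4$ and $r>\tau$. The symbol $O(\cdot)$ will refer to $\|\cdot\|_{r,q}$, uniformly in $\rho$.

By \eqref{kick}, $B$ conjugates $S_{v+\xi,E'}$ to $R_{\rho+g}P_f+O(\beta^2)$, where
\[
g=\frac{(\xi+E-E')\kappa}{4\pi},\qquad f=-\frac i2(\xi+E-E')b^2 .
\]
Both functions have the form $\beta\sum_{|l|\le1}F_l(x)e(lqx)$, with the $F_l$ bounded in $C^\infty$. For $f$ we solve $Y_l-e(-2\rho)Y_l(\cdot+\alpha)=F_l$. For $g$ we solve $Y_l-Y_l(\cdot+\alpha)=F_l-\int F_l$. The solutions are bounded in $C^\infty$, by the Diophantine conditions. In each case form $\beta\sum Y_l(x)e(lqx)$, and call the results $y$ and $u_1$.

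Since $e(q\alpha)=1+O(\beta)$, the map $R_{u_1}P_y=\id+O(\beta)$ conjugates the cocycle to
\[
R_{\rho+a_0+a\beta\cos2\pi qx}+O(\beta^2),\qquad a=\frac\eps{4\pi}\int\chi\kappa ,
\]
where $a_0$ is a constant. Note that $a\ge c\eps$, because $|z|<1$ bounds $\kappa$ from below. Let $w(x)=(a/2\pi)\sin2\pi qx$. Then $w(\cdot+\alpha)-w=a\beta\cos2\pi qx+O(\beta^2)$. So conjugating by $R_{-w}$ gives $R_{\rho+a_0}+O(\beta^2)$, and $a_0=O(\beta^2)$ by \eqref{rot}.

Now $\beta^2=o(1/q)$. Remove from $\Gamma$ the $\rho$ that violate \eqref{arith} with $\nu=\delta/8$. For the others, Proposition \ref{local} gives a conjugacy $o(1)$-close to $\id$ that leads to $R_\phi$, with $\phi-\rho=O(\beta^2)$. By Lemma \ref{cohom}, we pass from $R_\phi$ to $R_\rho$ by a rotation whose angle is at most $Cq^\tau\beta^2=o(1)$.

The total conjugacy is $B'=(\id+o(1))R_{-w}B$. Hence $z'=z+o(1)$ and $u'=u-w+o(1)$. Since $w$ oscillates rapidly, $\osc u'\ge\osc u+a/\pi-o(1)$.

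By Theorem \ref{rigid}, $B'$ is $C^\infty$ for almost every $\rho$. Its $C^k$ norms are measurable functions of $\rho$, by uniqueness and the Arzel\`a--Ascoli theorem. Removing a further set of measure less than $\delta/2$, we make them uniformly bounded and $\Gamma'$ compact.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $\eps_i=c/i$ with $\sum\eps_i^2\le c_0$. Starting from $v=0$, apply Lemma \ref{stepC} repeatedly, with $\chi_i$ given by Lemma \ref{stop} and with rapidly decreasing $\delta_i$. At step $i$ take $n$ so large that $\pa\xi_i$ satisfies \eqref{budget} and $\|\xi_i\|_{C^r}\le2^{-i}$ for $r=\tau(\alpha)-1/i$. Then $v=\sum\xi_i$ has the stated regularity, and $\Gamma_\infty=\bigcap\Gamma_i$ has positive measure.

For $\rho\in\Gamma_\infty$ we have $E_i\to E$ and $z_i\to z$ uniformly, with $|z|\le1$. The map $P_{z_i}$ conjugates the $i$-th cocycle to $R_{\phi_i}$, where $\phi_i=\rho+u_i-u_i(\cdot+\alpha)$. So $\phi_i\to\phi$ uniformly, and $P_z$ conjugates $S_{v,E}$ to $R_\phi$. By Lemma \ref{lip}, these energies form a set of positive measure.

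By minimality there is $k_i$, independent of $\rho$, such that
\[
\max_{k\le k_i}|\phi_i^{(k)}-k\rho|_0\ge\osc u_i-1 .
\]
We choose the later $\delta_j$ so small that $|\phi-\phi_i|_0\le1/k_i$. Since $\osc u_i\to\infty$, the sums $\phi^{(k)}-k\rho$ are unbounded.

Suppose that $(\alpha,R_\phi)$ were $C^0$-reducible. The constant matrix has bounded powers, so we may take it to be a rotation. Lifting the conjugacy equation then gives $\phi^{(k)}=k\rho'+O(1)$ for some $\rho'$. Necessarily $\rho'=\int\phi=\rho$, which is a contradiction.
\end{proof}

\section{Unbounded cocycles}\label{s6}

\subsection{Crossing a resonance}
Fix a smooth function $\omega:\R\to[0,1]$, supported in $[-1/8,1/8]$ and equal to $1$ on $[-1/16,1/16]$. Let
\[
0<\lambda<1/10,\qquad\zeta_0\in\C\setminus\{0\},\qquad\mu=|\zeta_0|/\sqrt\lambda .
\]
For large $N$, consider a real function $\vartheta$ and a complex function $\zeta$ on $[-1/4,1/4]$, with $\zeta$ supported in $[-1/8,1/8]$, such that
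\begin{equation}\label{hyp}
\vartheta(t)=\theta+\lambda t+o(1)\ \text{in }C^2,\qquad\sqrt N\,\zeta=\zeta_0\omega+o(1)\ \text{in }C^1 .
\end{equation}
The number $\theta$ may depend on $N$. Let $t_1<t_2<\cdots$ be the points in $[-1/4,1/4]$ of an arithmetic progression of step $1/N$. Put $M_l=R_{\vartheta(t_l)}P_{\zeta(t_l)}$, and write the full product as
\[
\cdots M_2M_1=R_{\varphi+\sum\vartheta(t_l)}P_z,\qquad|\varphi|\le1/2 .
\]

\begin{lemma}\label{cross}
There are absolute constants $\mu_*<1$, $C$ and $c$ such that the following holds for $\mu\le\mu_*$ and large $N$, uniformly for $(\lambda,\zeta_0)$ in compact sets.
\begin{enumerate}
\item[(a)] We have $|\varphi|+|z|\le C\mu$, and all partial products are $C\mu$-close to $\SO$.
\item[(b)] If $\nt{2\theta}\ge\lambda/3$, then $|\varphi|\le C\mu^2$, $z=o(1)$, and all partial products are $o(1)$-close to $\SO$.
\item[(c)] If $\nt{2\theta}\le\lambda/10$, then $|z|\ge c\mu$.
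\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=\zeta/(1-e(-2\vartheta))$, with $u=0$ where $\zeta=0$. Where $u$ is small, a second order expansion gives
\begin{gather*}
P_uR_\vartheta P_\zeta P_{-u}=R_\vartheta P_{u-\zeta}P_\zeta P_{-u}=R_{\vartheta+\psi}+O(|\zeta||u|^2),\\
\psi=\frac{\operatorname{Im}(u\bar\zeta)}{2\pi}=-\frac{|\zeta|^2}{4\pi}\cot2\pi\vartheta .
\end{gather*}
So the product of the $M_l$ over an interval of values of $t$ is $R_{\sum(\vartheta+\psi)(t_l)}+O(\mathcal E)$, provided that the quantity
\[
\mathcal E=\max|u|+\operatorname{Var}u+\sum|\zeta(t_l)||u(t_l)|^2,
\]
computed on this interval, is small.

If $\nt{2\theta}\ge\lambda/3$, then $\nt{2\vartheta}\ge\lambda/13$ on $[-1/8,1/8]$. Hence $\mathcal E=o(1)$ and $\sum|\psi(t_l)|\le C|\zeta_0|^2/\lambda=C\mu^2$. This proves (b), and (a) in this case.

Otherwise there is a unique $t_*$ with $2\vartheta(t_*)\in\Z$. It satisfies $|t_*|\le1/5$, and $\nt{2\vartheta(t)}$ is comparable to $\lambda|t-t_*|$. Let $K$ be a large absolute constant. The \emph{inner zone} is the interval $|t-t_*|<K/\sqrt{N\lambda}$, and the two remaining intervals are the \emph{outer zones}.

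In the outer zones,
\[
|u|\le\frac{C\mu}{\sqrt{N\lambda}\,|t-t_*|},\qquad|\pa u|\le\frac{C\mu}{\sqrt{N\lambda}\,|t-t_*|^2},\qquad|\zeta|\le C\mu\sqrt{\lambda/N}.
\]
So $\mathcal E\le C\mu/K$ in each of them. By \eqref{hyp}, $N\psi(t)=F/(t-t_*)+O(\mu^2)$ for some constant $F=O(\mu^2)$. The sum of $1/(N(t_l-t_*))$ over both outer zones is bounded, because the two sides cancel. Hence the sum of the $\psi(t_l)$ over both outer zones is $O(\mu^2)$.

In the inner zone, $\sum|\zeta(t_l)|\le CK\mu$. Let $\sigma_l$ be the sum of the $\vartheta(t_i)$ with $i<l$ in this zone. The product over the zone is
\[
R_{\sum\vartheta(t_l)}\bigl(P_Y+O(K^2\mu^2)\bigr),\qquad Y=\sum\zeta(t_l)e(-2\sigma_l).
\]
Together with the outer estimates, this proves (a).

The points $y_l=\sqrt{N\lambda}\,(t_l-t_*)$ have spacing $\sqrt{\lambda/N}$, and $2\sigma_l\equiv y_l^2-K^2+o(1)$ modulo $1$. In case (c) we have $\omega(t_*)=1$, so
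\[
|Y|=\mu\,\Bigl|\int_{-K}^Ke(-y^2)\,dy\Bigr|+o(1).
\]
The modulus of this Fresnel integral tends to $1/\sqrt2$ as $K\to\infty$. Since $|z|\ge|Y|-C\mu/K-CK^2\mu^2$, we obtain (c) by choosing first $K$ and then $\mu_*$.
\end{proof}

\subsection{The inductive step}
Let $\SL$ act on the hyperbolic plane of curvature $-1$, and let $o$ be the point fixed by $\SO$. Then $d(Bo,o)=2\ln\|B\|$, and $2\cosh d(Bo,o)$ is the sum of the squares of the entries of $B$. The matrix $R_\phi P_z$ has trace $2\sqrt{1+|z|^2}\cos2\pi\phi$. When it is elliptic, its fixed point $m$ satisfies
\begin{equation}\label{fix}
\tanh d(m,o)=\frac{|z|}{\sqrt{1+|z|^2}\,|\sin2\pi\phi|}.
\end{equation}

Let $\alpha_0=p_0/q_0$ be a reduced fraction, let $v\in C^\infty$, and let $\Lambda\subset[1/2,1]$ be compact of positive measure. Write $A=S_{v,E}$, and suppose that
\begin{equation}\label{ell}
0<|\operatorname{tr}A_{q_0}(x)|<2\qquad\text{for all }x\in\T,\ E\in\Lambda .
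\end{equation}
The fixed point $m(x)=m(x,E)$ of $A_{q_0}(x)$ is smooth, and $A(x)m(x)=m(x+\alpha_0)$. By \eqref{ell}, $A_{q_0}(x)$ acts as a rotation around $m(x)$ whose angle is not a multiple of $\pi$. Put
\[
h(E)=\max_xd(m(x),o),\qquad G(E)=\int_\T\cosh^2d(m(x),o)\,dx .
\]
We call $(\alpha_0,v,\Lambda)$ a \emph{configuration} if, in addition, $G\le4$ on $\Lambda$.

Fix a smooth $1$-periodic function $s_0$ with $s_0(t)=t$ on $[-1/4,1/4]$ and $|\pa s_0|\le7$.

\begin{prop}\label{stepB}
There are absolute constants $\eps_*,C,c>0$ with the following property. Let $(\alpha_0,v,\Lambda)$ be a configuration, let $\chi:\T\to[0,1]$ be smooth with $\int\chi\ge9/10$, and let $0<\eps\le\eps_*$. Assume that $\int_\Lambda(4-G)\,dE\ge1$. Then there are $x_0\in\T$ and, for a sequence of integers $q\to\infty$, configurations $(\alpha',v+\xi,\Lambda')$ with $\alpha'>\alpha_0$ and $\Lambda'\subset\Lambda$, such that
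\[
\alpha'\to\alpha_0,\qquad|\xi|_0\to0,\qquad\pa\xi=\eps\chi(x)\,\pa s_0(q(x-x_0))+o(1),
\]
and whose functions $G'$, $h'$ satisfy
\begin{align}
\int_{\Lambda'}(4-G')\,dE&\ge\int_\Lambda(4-G)\,dE-C\eps^2,\label{loss}\\
\int_{\Lambda'}e^{-h'}dE&\le\bigl(1-c\eps^2\ln(1/\eps)\bigr)\int_\Lambda e^{-h}dE.\label{gain}
\end{align}
\end{prop}

\begin{proof}
Below, $C$ and $c$ are absolute constants. The symbols $O(\cdot)$ and $o(1)$ refer to $q\to\infty$. They are uniform in $x$ and $E$, but may depend on the given data.

\emph{Step 1: choice of $x_0$.} Let $B(x,E)$ be the positive matrix sending $m(x,E)$ to $o$. It conjugates $A$ to rotations. Let $b$ and $\kappa$ be associated to it as in \eqref{kick}.

Since $A(x)$ sends $(0,1)$ to $(-1,0)$, the first column of $B(x+\alpha_0)$ has squared length $\kappa(x)$. Hence $\kappa(x)\kappa(x+\alpha_0)\ge1$, and $\kappa\ge1$ on at least half of $\T$. Also $\int\kappa^2dx\le4G\le16$. It follows that
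\[
\lambda(E):=\frac\eps{4\pi}\int\chi\kappa\,dx\in[\eps/40,\eps],
\]
and that for each $E\in\Lambda$ we have $1\le\kappa\le8$ on at least a quarter of $\T$.

By Fubini's theorem and Markov's inequality, we can choose $x_0$ as follows. With $\kappa_0=\kappa(x_0,\cdot)$ and $\Lambda_0=\Lambda\cap\{1\le\kappa_0\le8\}$,
\begin{equation}\label{x0}
\int_\Lambda\kappa_0^2\,dE\le256,\qquad\int_{\Lambda_0}e^{-h}dE\ge\frac18\int_\Lambda e^{-h}dE .
\end{equation}
Put $\zeta_0=-\frac i2\eps^{3/2}b(x_0,E)^2$ and $\mu=|\zeta_0|/\sqrt\lambda$. Then $c\eps\kappa_0\le\mu\le C\eps\kappa_0$.

\emph{Step 2: normal form.} The argument here is that of \cite{FK}; see also \cite{A}. For $E$ near $\Lambda$ and small $\sigma,\delta$, we claim that there are smooth functions $B$, $\phi$, $f$ of $(x,E,\sigma,\delta)$, with $B$ extending the previous one, such that
\begin{equation}\label{nf}
B(x+\alpha_0+\delta)\,S_{v+\sigma\chi,E}(x)\,B(x)^{-1}=R_\phi P_{\delta^5f}.
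\end{equation}
With the exponent $5$ replaced by $1$, this follows from ellipticity at $\delta=0$. To pass from the exponent $j$ to $j+1$, conjugate by $P_{\delta^jy}$, where $y-e(-2\phi)y(\cdot+\alpha_0)=f$ at $\delta=0$. This equation has a smooth solution, because the $q_0$-th power of the operator $y\mapsto e(-2\phi)y(\cdot+\alpha_0)$ is multiplication by a function that is nowhere equal to $1$.

Differentiate \eqref{nf} at $\sigma=\delta=0$, take the rotational component, and integrate in $x$. The terms coming from the variation of $B$ cancel, and \eqref{kick} gives
\begin{equation}\label{deriv}
\eps\int\pa_\sigma\phi\,dx=\lambda,\qquad\int\pa_E\phi\,dx=-\frac1{4\pi}\int\kappa\,dx<0 .
\end{equation}

\emph{Step 3: the perturbation.} Choose integers with
\[
pq_0-p_0q=1,\qquad p'q-pq'=1,\qquad q^4\le q'<q^4+q,
\]
and with $q$ large. Put $\alpha'=p'/q'$, $N=q'/q$ and $\delta=\alpha'-\alpha_0=O(1/q)$. Note that $q\alpha'=p+1/q'$. With $t=q(x-x_0)$, define
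\[
\sigma(x)=\frac\eps q\,s_0(t),\qquad\xi_*(x)=\frac{\eps^{3/2}}{\sqrt N}\,\omega(t),\qquad\xi=\sigma\chi+\xi_* .
\]
The formula for $\xi_*$ is used for $|t|\le1/2$, and $\xi_*=0$ on the rest of $\T$. Since $\pa\xi_*=O(q^{-1/2})$, the assertions on $\alpha'$ and $\xi$ hold.

Let $\hat B(x)=B(x,E,\sigma(x),\delta)$. Both $\sigma(x+\alpha')-\sigma(x)$ and $\delta^5$ are $O(1/(qq'))$. So, by \eqref{nf} and \eqref{kick}, $\hat B$ conjugates $(\alpha',S_{v+\xi,E})$ to
\begin{equation}\label{model}
R_{\psi(x)}P_{\hat z(x)}+O(1/(qq')).
\end{equation}
Here $\psi(x)$ is $\phi(x,E,\sigma(x),\delta)$ plus the angle given by \eqref{kick} for $\xi_*$ and $\hat B$, and $\hat z$ is the corresponding value of $z$. Outside the support of $\xi_*$, this extra angle and $\hat z$ vanish.

For $|t|\le1/4$ put
\[
\vartheta(t)=\sum_{j=0}^{q-1}\psi\Bigl(x_0+\frac tq+j\alpha'\Bigr),\qquad\zeta(t)=\hat z\Bigl(x_0+\frac tq\Bigr).
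\]
Only the point with $j=0$ can lie in the support of $\xi_*$. So the product of $q$ successive factors $R_\psi P_{\hat z}$, starting at $x_0+t/q$, is $R_{\vartheta(t)}P_{\zeta(t)}$. These $q$ steps replace $t$ by $t+1/N$.

At the $j$-th point, $\sigma$ equals $(\eps/q)s_0(t+j/q')$, and these points become equidistributed in $\T$. Differentiating in $t$ and using \eqref{deriv}, we get $\pa\vartheta=\lambda+o(1)$ and $\pa^2\vartheta=o(1)$. Thus \eqref{hyp} holds with $\theta=\theta(E):=\vartheta(0)$.

Let $\Theta(E)=q'\int\psi\,dx$. Every orbit of $\alpha'$ is a coset of $\frac1{q'}\Z$, and $\pa^2\psi=O(q)$. So the sum of $\psi$ over any orbit is $\Theta+O(q/q')=\Theta+o(1)$.

Every orbit contains a point $x_1$ with $t\in[-1/4,-1/4+1/N)$. Starting from $x_1$, the product of the $R_\psi P_{\hat z}$ over one period consists of the product studied in Lemma \ref{cross}, followed by rotations. Assume that $\mu\le\mu_*$. Then the partial products are bounded, so the errors in \eqref{model} add up to $o(1)$. The true product over one period, conjugated by $\hat B(x_1)$, is therefore
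\begin{equation}\label{mono}
R_{\Theta+\varphi}P_z+o(1),
\end{equation}
with $\varphi$ and $z$ as in Lemma \ref{cross}. The bounds of that lemma on partial products also persist, up to $o(1)$.

\emph{Step 4: exclusion of energies.} Let $C_1$ be a large absolute constant. Let $\Lambda''$ be the compact set of $E\in\Lambda$ with $\mu\le\mu_*$ for which
\[
\nt{4\Theta}\ge C_1\mu,\qquad\text{or}\qquad\nt{2\theta}\ge\lambda/3\ \text{ and }\ \nt{4\Theta}\ge C_1\mu^2 .
\]
On $\Lambda''$, put $a=\mu/\nt{2\Theta}$ if $\nt{2\theta}<\lambda/3$, and $a=0$ otherwise. Thus $a\le2/C_1$.

Recall that $\mu$ is bounded away from $0$ independently of $q$. By \eqref{mono} and Lemma \ref{cross}, the new cocycle satisfies \eqref{ell} on $\Lambda''$. By \eqref{fix} and the bounds on partial products, its invariant section $m'$ satisfies
\begin{equation}\label{upper}
d(m'(x),m(x))\le Ca+o(1)\le1\qquad\text{for all }x .
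\end{equation}
Let $\Lambda_1$ be the set of $E\in\Lambda''\cap\Lambda_0$ with $\nt{2\theta}\le\lambda/10$. For $E\in\Lambda_1$, part (c) of the lemma and \eqref{fix} give
\begin{equation}\label{lower}
d(m'(x),m(x))\ge ca
\end{equation}
at $x=x_1$. The same holds at the next $q$ iterates of $x_1$, since along them \eqref{model} is a rotation up to the error term. These points are $(2/q)$-dense in $\T$.

By \eqref{deriv}, $\pa_E\theta/q$ and $\pa_E\Theta/q'$ converge uniformly near $\Lambda$ to the same continuous negative function. Since $q\to\infty$ and $q'/q\to\infty$, the pair $(\theta,\Theta)$ becomes equidistributed in $\T^2$ as $E$ runs over any interval near $\Lambda$. In the limit we may therefore integrate over $\theta$ and $\Theta$ as independent uniform variables. Using \eqref{x0}, we get for large $q$
\begin{gather}
|\Lambda\setminus\Lambda''|\le|\Lambda\cap\{\mu>\mu_*\}|+C\int_\Lambda(\mu^2+\lambda\mu)\,dE\le C\eps^2,\label{m1}\\
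\int_{\Lambda''}a^2\,dE\le C\int_\Lambda\lambda\mu\,dE\le C\eps^2,\label{m2}\\
\int_{\Lambda_1}ae^{-h}dE\ge c\int_{\Lambda_0}\lambda\mu\ln(1/\mu)\,e^{-h}dE\ge c\eps^2\ln(1/\eps)\int_\Lambda e^{-h}dE.\label{m3}
\end{gather}
The logarithm comes from integrating $1/\nt{2\Theta}$ over $\{\nt{4\Theta}\ge C_1\mu\}$.

\emph{Step 5: the effect on $G$ and $h$.} The new cocycle converges to the old one, and $m'$ stays bounded. So for each fixed $k$ and for $E\in\Lambda''$,
\begin{equation}\label{spin}
m'(x+kq_0\alpha')=A_{q_0}(x)^km'(x)+o(1).
\end{equation}
The points $A_{q_0}(x)^km'(x)$ lie on the circle of radius $\ell=d(m'(x),m(x))$ around $m(x)$. If $\gamma$ is the angle at $m(x)$ between such a point and the direction pointing away from $o$, then its distance $d$ to $o$ is given by
\begin{equation}\label{cosine}
\cosh d=\cosh d(m(x),o)\cosh\ell+\sinh d(m(x),o)\sinh\ell\,\cos\gamma .
\end{equation}

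The rotation angle of $A_{q_0}(x)$ stays away from $0$. So the average of $\cos\gamma$ over $0\le k<k_1$ is $O(1/k_1)$. Square \eqref{cosine}, average over $k$, and integrate in $x$. Using \eqref{spin}, \eqref{upper} and the invariance of Lebesgue measure, and then letting $k_1$ grow, we find
\[
G'\le G+Ca^2+o(1)\qquad\text{on }\Lambda''.
\]
Put $\Lambda'=\Lambda''\cap\{G'\le4\}$. Then $\int_{\Lambda'}(4-G')\ge\int_{\Lambda''}(4-G')$, and \eqref{loss} follows from \eqref{m1} and \eqref{m2}. In particular $|\Lambda'|>0$.

The rotation angle is not a multiple of $\pi$, so its multiples come arbitrarily close to being within $\pi/3$ of any given angle. By compactness, some $k$, bounded independently of $q$, gives $|\gamma|\le2\pi/5$. The distance to $o$ is convex along geodesics, so for this $k$ we have $d\ge d(m(x),o)+\ell/4$.

Apply this at a point $x$ within $2/q$ of a maximum point of $d(m(\cdot),o)$. If $E\in\Lambda_1$, choose $x$ so that \eqref{lower} holds. We get $h'\ge h-o(1)$ on $\Lambda''$, and $h'\ge h+ca-o(1)$ on $\Lambda_1$. As $a$ is bounded, \eqref{gain} follows from \eqref{m3}.
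\end{proof}

\begin{proof}[Proof of Theorem B]
Start with the configuration $(0,0,[1/2,1])$. For it $G=(1-E^2/4)^{-1}\le4/3$, so $\int(4-G)\,dE\ge4/3$. Let
\[
\eps_i=\frac{c}{\sqrt i\,\ln(i+1)},
\]
with $c$ small. Then $\sum\eps_i^2$ is as small as we wish, while $\sum\eps_i^2\ln(1/\eps_i)=\infty$.

Apply Proposition \ref{stepB} repeatedly, with $\chi_i$ given by Lemma \ref{stop}. At each step take $q$ so large that \eqref{budget} holds and $|\xi_i|_0\le2^{-i}$. We obtain configurations $(\alpha_i,v_i,\Lambda_i)$ with $v_i\to v$ in $C^1$.

By \eqref{loss}, $\int_{\Lambda_i}(4-G_i)\,dE\ge1$ for all $i$. So $\Lambda_\infty=\bigcap\Lambda_i$ has measure at least $1/4$. By \eqref{gain}, $\int_{\Lambda_\infty}e^{-h_i}dE\to0$. Hence $\sup_ih_i(E)=\infty$ for almost every $E\in\Lambda_\infty$.

At stage $i$ the transfer matrices are bounded on $\T\times\Lambda_i$. Some power of the product over one period rotates around $m(x)$ by an angle between $\pi/2$ and $3\pi/2$, and such a power moves $o$ by at least $d(m(x),o)$. By compactness there is $k_i$ such that, for all $E\in\Lambda_i$,
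\[
\max_x\|A_{k_i}(x)\|<e^{k_i/i},\qquad\max_{k\le k_i}\max_x\|A_k(x)\|>\tfrac12e^{h_i(E)/2}.
\]
We take the later values of $q$ so large that these inequalities still hold for the limit $(\alpha,v)$. We also arrange that $0<\alpha-\alpha_i<1/(iq^{(i)})$, where $q^{(i)}$ is the denominator of $\alpha_i$. This forces $\alpha$ to be irrational.

The first inequality gives $L(\alpha,S_{v,E})=0$ on $\Lambda_\infty$. The second shows that the transfer matrices are unbounded for almost every $E\in\Lambda_\infty$.
\end{proof}

\begin{thebibliography}{CGYZ}

\bibitem[AF]{AF} F. Argentieri and B. Fayad, Reducibility without KAM, arXiv:2305.16977.

\bibitem[A]{A} A. Avila, On the Kotani--Last and Schr\"odinger conjectures, \emph{J. Amer. Math. Soc.} \textbf{28} (2015), 579--616.

\bibitem[AFK]{AFK} A. Avila, B. Fayad and R. Krikorian, A KAM scheme for $\SL$ cocycles with Liouvillean frequencies, \emph{Geom. Funct. Anal.} \textbf{21} (2011), 1001--1019.

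\bibitem[AJ]{AJ} A. Avila and S. Jitomirskaya, Almost localization and almost reducibility, \emph{J. Eur. Math. Soc.} \textbf{12} (2010), 93--131.

\bibitem[AK1]{AK1} A. Avila and R. Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles, \emph{Ann. of Math.} \textbf{164} (2006), 911--940.

\bibitem[AK2]{AK2} A. Avila and R. Krikorian, Monotonic cocycles, \emph{Invent. Math.} \textbf{202} (2015), 271--331.

\bibitem[CG]{CG} A. Cai and L. Ge, Reducibility of finitely differentiable quasi-periodic cocycles and its spectral applications, arXiv:1712.09041.

\bibitem[Ch]{Ch} C. Chavaudret, Almost reducibility for finitely differentiable $\SL$-valued quasi-periodic cocycles, arXiv:1011.1765.

\bibitem[CGYZ]{CGYZ} H. Cheng, L. Ge, J. You and Q. Zhou, Global rigidity for ultra-differentiable quasiperiodic cocycles and its spectral applications, arXiv:2101.11150.

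\bibitem[DS]{DS} P. Deift and B. Simon, Almost periodic Schr\"odinger operators III. The absolutely continuous spectrum in one dimension, \emph{Comm. Math. Phys.} \textbf{90} (1983), 389--411.

\bibitem[FK]{FK} B. Fayad and R. Krikorian, Rigidity results for quasiperiodic $\SL$-cocycles, \emph{J. Mod. Dyn.} \textbf{3} (2009), 479--510.

\bibitem[H]{H} M. Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, \emph{Publ. Math. IH\'ES} \textbf{49} (1979), 5--233.

\bibitem[JM]{JM} R. Johnson and J. Moser, The rotation number for almost periodic potentials, \emph{Comm. Math. Phys.} \textbf{84} (1982), 403--438.

\bibitem[LS]{LS} Y. Last and B. Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators, \emph{Invent. Math.} \textbf{135} (1999), 329--367.

\bibitem[MJ]{MJ} C. A. Marx and S. Jitomirskaya, Dynamics and spectral theory of quasi-periodic Schr\"odinger-type operators, \emph{Ergodic Theory Dynam. Systems} \textbf{37} (2017), 2353--2393.

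\bibitem[R]{R} H. R\"ussmann, On optimal estimates for the solutions of linear difference equations on the circle, \emph{Celestial Mech.} \textbf{14} (1976), 33--37.

\bibitem[S]{S} B. Simon, Kotani theory for one-dimensional stochastic Jacobi matrices, \emph{Comm. Math. Phys.} \textbf{89} (1983), 227--234.

\bibitem[WY]{WY} X. Wang and J. You, Admissible Fourier lengths, KAM reducibility, and spectral applications, arXiv:2609.11025.

\bibitem[Z]{Z} C. Zener, Non-adiabatic crossing of energy levels, \emph{Proc. Roy. Soc. London A} \textbf{137} (1932), 696--702.

\end{thebibliography}

\end{document}
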